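\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypotheses}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathbb W}
\newcommand{\CM}{\mathcal H}
\newcommand{\X}{\mathcal X}
\newcommand{\F}{\mathcal F}
\newcommand{\RR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Gradient estimates for hypoelliptic Navier--Stokes equations]{Pointwise gradient estimates and Poincar\'e inequalities for the two-dimensional Navier--Stokes equations with degenerate noise}
\author{Claude}
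\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the transition semigroup of the Navier--Stokes equations on the two-dimensional torus, at arbitrary viscosity, when the noise acts on as few as four modes. For every $p>1$ we prove the pointwise estimate $|DP_tf(x)|\le Ce^{\eta|x|^2-\gamma t}(P_t|Df|^p(x))^{1/p}$, which contains no term of order zero. We deduce exponential contraction in Wasserstein distances of every finite order and $L^q$--$L^p$ Poincar\'e inequalities, $q<p$, for the invariant measure.
\end{abstract}

\maketitle

\section{Introduction}

Pointwise estimates of the form
\begin{equation}\label{classical}
|DP_tf|\le Ce^{-\gamma t}(P_t|Df|^p)^{1/p}
\end{equation}
are a basic tool in the analysis of a Markov semigroup $\{P_t\}_{t\ge0}$. They yield functional inequalities for the invariant measure, even when this measure is not known explicitly, and they are dual to contraction estimates in Wasserstein distances (see \cite{BGL,Ku}).

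Estimate \eqref{classical} is classical under a positive curvature condition \cite{BGL} and for strictly dissipative stochastic partial differential equations \cite{DP}. For non-reversible dynamics without global dissipativity the question is delicate already in finite dimension. Sufficient conditions for \eqref{classical} and for related inequalities can be found in \cite{W,M1,M2,MW} and, for some hypoelliptic diffusions, in \cite{Bau}.

The main model in infinite dimension is the Navier--Stokes system on $\mathbb T^2=\R^2/(2\pi\Z)^2$. In terms of the vorticity it reads
\begin{equation}\label{ns}
dw=\big(\nu\Delta w-(\mathcal Kw)\cdot\nabla w+Q\bar g\big)dt+Q\,dW,\qquad w_0=x\in H,
\end{equation}
where $H$ is the space of square integrable functions with zero mean, $\mathcal K$ is the Biot--Savart operator and $Q$ has finite rank. If $\nu$ is large compared with the forcing, the linearized flow contracts in mean and bounds like \eqref{classical} follow from the chain rule. This is the regime in which the Kolmogorov operator is studied in \cite{BDD}. For arbitrary $\nu$, ergodicity was proved in \cite{BKL,EMS,KS00} when all the unstable modes are forced, and exponential convergence in total variation was proved in \cite{GM} for rough nondegenerate noise. For noise acting on a few modes only, Mattingly and Pardoux \cite{MP} showed that the Malliavin matrix is nondegenerate, and Hairer and Mattingly \cite{HM06,HM08} proved unique ergodicity and a spectral gap in a Wasserstein distance of order one. Mixing has since been obtained for other degenerate noises (see e.g. \cite{KNS,LXZ}).

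The results of \cite{HM08} rest on the estimate
\begin{equation}\label{hm}
|DP_tf(x)|\le Ce^{\eta|x|^2}\Big(C_\alpha\sqrt{P_t|f|^2(x)}+\alpha\sqrt{P_t|Df|^2(x)}\Big),\qquad t\ge t_\alpha,
\end{equation}
where $\alpha>0$ is arbitrary. Its resemblance to the classical gradient bounds, and the absence of an evident link with them, are noted in \cite[Remark 3.3]{HM08}. The term of order zero in \eqref{hm} does not decay, and the spectral gap of \cite{HM08} is expressed in a weighted supremum norm of $f$ and $Df$. Neither statement controls the oscillation of $f$ by an integral of $|Df|$. To our knowledge, it was not known whether the term of order zero can be removed, nor whether the invariant measure $\mu$ satisfies an inequality of Poincar\'e type, for degenerate noise and small viscosity.

In this paper we answer both questions, under the assumptions of \cite{HM08} and for every $\nu>0$. We prove that, for every $p\in(1,\infty)$ and $\eta>0$,
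\begin{equation}\label{intro-grad}
|DP_tf(x)|\le Ce^{\eta|x|^2-\gamma t}\big(P_t|Df|^p(x)\big)^{1/p},\qquad t\ge0,\ x\in H,
\end{equation}
and that
\begin{equation}\label{intro-poi}
\|f-\mu(f)\|_{L^q(\mu)}\le C\|Df\|_{L^p(\mu)},\qquad 1\le q<p<\infty
\end{equation}
(see Theorem \ref{thm-ns}). As consequences, the transition probabilities contract in Wasserstein distances of every finite order, with Lipschitz dependence on the initial datum, and the semigroup decays exponentially in a weighted Sobolev seminorm built on $\mu$. We also obtain lower bounds for the stationary laws of nonlinear observables such as the energy and the enstrophy. We do not reach the endpoints $p=1$ in \eqref{intro-grad} and $q=p$ in \eqref{intro-poi}, and our constants are not explicit.

The difficulty is that $|Df|$ may be evaluated only at points distributed like the solution, so two solutions cannot be compared along the segment that joins them. We construct instead an operator $\RR$ which strictly contracts gradients and differs from $P_L$, for a suitable $L$, by a quantity controlled by the gradient. The function $\RR f(x)$ is the mean of $f$ along a controlled trajectory which starts at $x$ and follows a reference trajectory independent of $x$. The control may be expensive, but its cost is beaten by the contraction it produces. Iterating $\RR$ gives a Poincar\'e inequality for the transition probabilities, uniformly in time, and a martingale argument turns this into \eqref{intro-grad}.

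Several ingredients come from earlier work. Making a trajectory follow another one by shifting the noise is the asymptotic coupling method (see e.g. \cite{H}). Shifts built from an approximate right inverse of the derivative with respect to the noise are used infinitesimally in \cite{HM06} and, for bounded noise, in \cite{KNS}. Proposition \ref{pro-ly} is a variant of \eqref{hm}. Dominating derivatives by a positive scalar semigroup, propagating the bound by the semigroup law and integrating it to get $L^p$-estimates is a standard scheme for operators with unbounded coefficients (see e.g. \cite[Sections 3 and 5]{AFL}). From the hypoelliptic theory of \eqref{ns} we need only the qualitative result of \cite{MP}.

Here is the plan of the paper. Section \ref{sect-2} contains the hypotheses, stated for an abstract random map, and some rough estimates. In Section \ref{sect-3} we construct the operator $\RR$. The pointwise estimates are proved in Section \ref{sect-4} and their consequences in Section \ref{sect-5}. In Section \ref{sect-6} we apply the results to \eqref{ns}, using a priori bounds collected in the Appendix.

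\smallskip
{\bf General notation.} $H$ is a real separable Hilbert space with norm $|\cdot|$, and $B_R$ is its closed ball of radius $R$ centred at $0$. We write $\|\cdot\|$ for operator norms, $\|Y\|_\sigma=(\E|Y|^\sigma)^{1/\sigma}$ for a random variable $Y$, and $p'=p/(p-1)$. The Wasserstein distance of order $\sigma$ on $H$ is denoted by $\mathcal W_\sigma$. The letter $C$ stands for constants which may change from line to line and never depend on the function $f$, on the point $x$ or on time.

{\bf Function spaces.} $C^1_b(H)$ consists of the bounded functions with bounded and continuous Fr\'echet derivative. $E$ is the space of continuous paths $\omega:[0,1]\to\R^d$ with $\omega(0)=0$, endowed with the supremum norm $\|\cdot\|_E$ and the Wiener measure $\W$. Its Cameron--Martin space is $\CM$, and $\CM_0$ is the dense subspace of $\CM$ formed by the $C^2$ paths. For $k\in\CM_0$ the Wiener integral $I_k(\omega)=k'(1)\cdot\omega(1)-\int_0^1k''\cdot\omega\,dt$ is a bounded linear functional on $E$.

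\section{Assumptions and preliminaries}\label{sect-2}

Given a map $S:H\times E\to H$ and independent random variables $\omega_1,\omega_2,\ldots$ with law $\W$, we consider the Markov chain
\[
w_0^x=x,\qquad w_n^x=S(w_{n-1}^x,\omega_n).
\]
We set $P_nf(x)=\E f(w_n^x)$, $P=P_1$ and $\F_n=\sigma(\omega_1,\ldots,\omega_n)$, and we drop the superscript $x$ when no confusion can arise. The following conditions are assumed throughout Sections \ref{sect-2}--\ref{sect-5}.

\begin{hyp}\label{hyp}
\begin{enumerate}[\rm(i)]
\item $S$ is of class $C^1$ and maps bounded sets into relatively compact sets. Its derivative is bounded on bounded sets and $D_xS(x,\omega)$ is always a compact operator.
\item For every $x\in H$, the space $D_\omega S(x,\omega)\CM$ is dense in $H$ for $\W$-almost every $\omega$.
\item There exist $\lambda>0$, $\theta_0\in(0,1)$ and $K_0\ge1$ such that
\[
\E\exp(\lambda|w_1^x|^2)\le K_0\exp(\theta_0\lambda|x|^2),\qquad x\in H.
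\]
Moreover, $Z_x:=\|D_xS(x,\omega_1)\|_{\mathcal L(H)}+\|D_\omega S(x,\omega_1)\|_{\mathcal L(\CM;H)}$ satisfies $\|Z_x\|_\sigma\le C_{\sigma,\eps}e^{\eps|x|^2}$ for all $\sigma\in[1,\infty)$, $\eps>0$ and $x\in H$.
\item There exists $\kappa\in(0,1)$ with the following property. For every $\rho>0$ there is a Borel set $O_\rho\subset E$ with $\W(O_\rho)>0$ such that
\[
|S(x,\omega)|\le\kappa|x|+\rho,\qquad \|D_xS(x,\omega)\|\le C_{\rho,\eps}e^{\eps|x|^2}
\]
for all $\omega\in O_\rho$, $x\in H$ and $\eps>0$.
\end{enumerate}
\end{hyp}

We fix $1\le q<p<\infty$, define $s$ by $1/s=1/q-1/p$ and note that $s\ge p'$. We also fix $\eta\in(0,\lambda/(2s)]$ and set
\[
U(x)=e^{\eta|x|^2},\qquad \theta=\frac{1+\theta_0}2 .
\]
Constants may depend on $p$, $q$ and $\eta$. Let $\X$ be the space of bounded functions $f\in C^1(H)$ such that $|Df|/U$ is bounded. For $f\in\X$ and $n\ge0$ we define
\[
G_nf(x)=\Big\|\frac{|Df|}{U}(w_n^x)\Big\|_p=\big(P_n(U^{-p}|Df|^p)(x)\big)^{1/p}.
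\]
The Markov property gives $\|G_mf(w^x_n)\|_p=G_{n+m}f(x)$. Hence we have the following rule, which will be used repeatedly:
\begin{equation}\label{rule}
|Dg|\le c\,U\,G_mf\quad\Longrightarrow\quad G_ng\le c\,G_{n+m}f .
\end{equation}
Iterating Hypothesis \ref{hyp}(iii) by means of Jensen's inequality, we get, with $K_1=K_0^{1/(1-\theta_0)}$,
\begin{equation}\label{lyap}
\E e^{\lambda|w_n^x|^2}\le K_1e^{\theta_0\lambda|x|^2},\qquad \|U(w_n^x)\|_{2s}\le K_1U(x)^{\theta_0},\qquad n\ge1 .
\end{equation}
Therefore H\"older's inequality yields
\begin{equation}\label{holder}
\|(U^\theta G_mf)(w_n^x)\|_q\le K_1U(x)^\theta G_{n+m}f(x),\qquad n,m\ge0 .
\end{equation}

We shall use three classical facts. The first is the Cameron--Martin formula
\begin{equation}\label{cm}
\int_EF(\omega+k)\,\W(d\omega)=\int_EF(\omega)e^{I_k(\omega)-|k|_\CM^2/2}\,\W(d\omega),\qquad k\in\CM_0 .
\end{equation}
The second is the Maurey--Pisier inequality \cite{Pi}: if $F\in C^1(E)$ is bounded and $D_\CM F$ is its gradient along $\CM$, then
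\begin{equation}\label{pisier}
\|F(\omega_1)-\E F(\omega_1)\|_q\le C_q\big\||D_\CM F(\omega_1)|_\CM\big\|_q .
\end{equation}
The third concerns a martingale $(M_k)_{k=0}^n$ with increments $d_k=M_{k+1}-M_k$. By Burkholder's inequality \cite{Bur}, $\|(\sum_kd_k^2)^{1/2}\|_p\le C_p\|M_n\|_p$. The left-hand side dominates the $\ell^{p\vee2}$-norm of the sequence $(\|d_k\|_p)$, so that
\begin{equation}\label{burk}
\min_{0\le k<n}\|d_k\|_p\le C_p\,n^{-1/(p\vee2)}\|M_n\|_p .
\end{equation}

\begin{lem}\label{lem-rough}
There exists $C_0\ge1$ such that, for every $f\in\X$ and $n\ge1$, the function $P_nf$ belongs to $\X$ and
\begin{align}
|DP_nf(x)|&\le C_0^n\,U(x)^\theta G_nf(x),\label{rough1}\\
\|f(w_n^x)-P_nf(x)\|_q&\le C_0^n\,U(x)^\theta G_nf(x).\label{rough2}
\end{align}
\end{lem}

\begin{proof}
By \eqref{lyap} and Hypothesis \ref{hyp}(iii) with $\eps=(\theta-\theta_0)\eta$, there is $c\ge1$ such that $\|Z_xU(w_1^x)\|_s\le cU(x)^\theta$. Hence
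\begin{equation}\label{onestep}
\big\|Z_x|Df|(w_1^x)\big\|_q\le cU(x)^\theta G_1f(x).
\end{equation}
Since $s>1$, the variables $Z_x|Df|(w_1^x)$ are uniformly integrable for $x$ in bounded sets. So $Pf\in C^1(H)$ and
\begin{equation}\label{chain}
DPf(x)=\E\big[D_xS(x,\omega_1)^*Df(w_1^x)\big].
\end{equation}
Thus $|DPf|\le cU^\theta G_1f$, and \eqref{rule} gives $|DP_nf|\le c^nU^\theta G_nf$ by induction. In particular $P_nf\in\X$.

For $n=1$, estimate \eqref{rough2} follows from \eqref{pisier} and \eqref{onestep}. In general we write
\[
f(w_n)-P_nf(x)=\sum_{k=0}^{n-1}\big(P_{n-k-1}f(w_{k+1})-P_{n-k}f(w_k)\big).
\]
By the case $n=1$ and \eqref{rule}, the $L^q$-norm of the $k$-th term, conditionally on $\F_k$, is at most $C_qc^{n-k}(U^\theta G_{n-k}f)(w_k)$. By \eqref{holder}, the norm of the sum is at most $nC_qK_1c^nU(x)^\theta G_nf(x)$. It remains to choose $C_0$ large.
\end{proof}

\section{An operator which contracts gradients}\label{sect-3}

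We first show that, outside a set of small measure, a variation of the initial datum can be almost cancelled by a variation of the noise taken from a finite list.

\begin{lem}\label{lem-control}
Let $\Sigma\subset H$ be compact and $\beta\in(0,1)$. There exist $r\in(0,1]$, a finite Borel partition $\{\Sigma_j\}$ of $\Sigma$ and, for each $j$, finitely many compact sets $E_{ji}\subset E$ and finite rank operators $\Phi_{ji}\in\mathcal L(H;\CM)$ with range in $\CM_0$, such that
\begin{enumerate}[\rm(a)]
\item $\sum_i\W(E_{ji})\ge1-\beta$, and $\dist(E_{ji},E_{ji'})>2r$ if $i\ne i'$;
\item $\|D_xS(x,\omega)+D_\omega S(x,\omega)\Phi_{ji}\|\le\beta$ whenever $\dist(x,\Sigma_j)\le r$ and $\dist(\omega,E_{ji})\le r$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix countable dense subsets of $H$ and of $\CM_0$. Let $(\Phi_i)$ enumerate the finite sums $\sum_l\langle\cdot,a_l\rangle k_l$ with $a_l$ and $k_l$ in these subsets. For $y\in\Sigma$ consider the open sets
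\[
V_i=\{\omega\in E:\|D_xS(y,\omega)+D_\omega S(y,\omega)\Phi_i\|<\beta\}.
\]
The compact operator $D_xS(y,\omega)$ is a norm limit of operators $\sum_l\langle\cdot,a_l\rangle b_l$ of finite rank. For almost every $\omega$, each $b_l$ can be approximated by vectors $-D_\omega S(y,\omega)k_l$, by Hypothesis \ref{hyp}(ii). Hence $\W(\bigcup_iV_i)=1$.

By inner regularity we find finitely many disjoint compact sets $E_i\subset V_i$ of total measure at least $1-\beta$. By compactness and the continuity of the derivative of $S$, there is $r_y\in(0,1]$ such that the mutual distances of the $E_i$ exceed $2r_y$ and the inequality in (b) holds when $|x-y|\le2r_y$ and $\dist(\omega,E_i)\le r_y$. Cover $\Sigma$ by finitely many open balls with centres $y_j$ and radii $r_{y_j}$, choose a partition subordinate to this cover, and take $r=\min_jr_{y_j}$.
\end{proof}

The first application is an $L^p$ version of \eqref{hm}.

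\begin{pro}\label{pro-ly}
For every $\alpha>0$ there exist $R,C_\alpha>0$ such that, for all $f\in\X$ and $x\in H$,
\begin{equation}\label{ly}
|DP_2f(x)|\le\alpha U(x)G_2f(x)+C_\alpha\one_{B_R}(x)\,\E|f(w_2^x)-P_2f(x)| .
\end{equation}
\end{pro}

\begin{proof}
{\em Step 1.} We claim that, for every compact set $\Sigma\subset H$ and every $\alpha'>0$, there is $C$ such that
\begin{equation}\label{ly1}
|DPf(y)|\le\alpha'G_1f(y)+C\,\E|f(w_1^y)-Pf(y)|,\qquad y\in\Sigma .
\end{equation}
Apply Lemma \ref{lem-control}, with $\beta$ to be chosen. Fix $y\in\Sigma_j$ and a unit vector $\xi\in H$, and set
\[
\chi_i(\omega)=\big(1-r^{-1}\dist(\omega,E_{ji})\big)^+,\qquad k_i=\Phi_{ji}\xi,\qquad F=f(S(y,\cdot))-Pf(y).
\]
The functions $\chi_i$ have disjoint bounded supports. By \eqref{chain},
\[
\langle DPf(y),\xi\rangle=\E\Big\langle Df(w_1^y),\Big(D_xS+\sum_i\chi_iD_\omega S\,\Phi_{ji}\Big)\xi\Big\rangle-\sum_i\E[\chi_i\,\partial_{k_i}F].
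\]
The operator in the first term has norm at most $\beta+Z_y\one_{\{\omega_1\notin\bigcup_iE_{ji}\}}$. By H\"older's inequality, this term is bounded by
\[
\big(\beta+\beta^{1/(4p')}\|Z_y\|_{4p'}\big)\|U(w_1^y)\|_{2p'}\,G_1f(y).
\]
This is at most $\alpha'G_1f(y)$, for all $y\in\Sigma$, if $\beta$ is small.

For the other terms, \eqref{cm} gives, for $t\in(0,1]$,
\[
\int_E\chi_i(\omega)\frac{F(\omega+tk_i)-F(\omega)}t\,d\W=\int_EF(\omega)\frac{\chi_i(\omega-tk_i)e^{tI_{k_i}(\omega)-t^2|k_i|_\CM^2/2}-\chi_i(\omega)}t\,d\W .
\]
The last quotient is bounded, uniformly in $t$, $\omega$ and $\xi$. Indeed, $\chi_i$ is Lipschitz continuous with bounded support, and $k_i$ lies in a bounded subset of a finite dimensional subspace of $\CM_0$. Letting $t\to0$ we obtain $|\E[\chi_i\partial_{k_i}F]|\le C\E|F|$, and \eqref{ly1} follows.

{\em Step 2.} Choose $R$ such that $C_0^2U^{\theta-1}\le\alpha$ outside $B_R$. There \eqref{ly} follows from \eqref{rough1}. For $x\in B_R$ we use \eqref{chain} with $Pf$ in place of $f$, and we split the expectation according to the size of $\omega_1$.

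By \eqref{rough1}, the contribution of $\{\|\omega_1\|_E>\rho\}$ is at most
\[
C_0\big\|\one_{\{\|\omega_1\|_E>\rho\}}Z_xU(w_1^x)\big\|_{p'}G_2f(x).
\]
We fix $\rho$ so large that this is at most $\frac\alpha2G_2f(x)$ for all $x\in B_R$. On $\{\|\omega_1\|_E\le\rho\}$, the point $w_1^x$ lies in a fixed compact set $\Sigma$ and $\|D_xS(x,\omega_1)\|$ is bounded by a constant $M$. By \eqref{ly1} with $\alpha'=\alpha/(2M)$, the contribution of this event is at most
\[
\tfrac\alpha2G_2f(x)+C\,\E|f(w_2)-Pf(w_1)|\le\tfrac\alpha2G_2f(x)+2C\,\E|f(w_2)-P_2f(x)| .\qedhere
\]
\end{proof}

The second application is the main construction of the paper. Unlike \eqref{ly}, estimate \eqref{R1} has no term of order zero.

\begin{thm}\label{thm-R}
There exist $L\in\N$, $C>0$ and a linear operator $\RR:\X\to\X$ such that, for every $f\in\X$,
\begin{align}
|D\RR f|&\le\tfrac12\,U\,G_Lf,\label{R1}\\
|\RR f-P_Lf|&\le C\,U^\theta G_Lf.\label{R2}
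\end{align}
\end{thm}

\begin{proof}
{\em Step 1: a controlled step.} By Hypothesis \ref{hyp}(iii) and Chebyshev's inequality, there is $R_0$ such that $\PP(|w_1^y|>R_0)\le\frac18$ for all $y\in B_{R_0}$. Choose a ball $V\subset E$ with $\W(V)\ge\frac78$. The set
\[
\Sigma=\{0\}\cup\big(B_{R_0}\cap\overline{S(B_{R_0}\times V)}\big)
\]
is compact, and $\PP(w_1^y\in\Sigma)\ge\frac34$ for all $y\in\Sigma$. Apply Lemma \ref{lem-control} to $\Sigma$ with $\beta=\frac18$. For $y\in\Sigma_j$ let
\[
A(y)=\Big\{\omega\in\bigcup_iE_{ji}:S(y,\omega)\in\Sigma\Big\},\qquad\text{so that}\quad\W(A(y))\ge\tfrac12 .
\]
Fix $r_0\in(0,r]$ so small that, for all $j,i$ and $|z|\le r_0$, the path $k=\Phi_{ji}z$ satisfies $\|k\|_E\le r$ and $e^{I_k}\le2$ on $E_{ji}+k$. For $y\in\Sigma_j$, $\omega\in A(y)\cap E_{ji}$ and $|x-y|\le r_0$ we define
\[
\Psi(x,y,\omega)=S\big(x,\omega+\Phi_{ji}(x-y)\big).
\]
Since $\Psi(y,y,\omega)=S(y,\omega)$, property (b) of the lemma gives
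\begin{equation}\label{psi1}
\|D_x\Psi(x,y,\omega)\|\le\tfrac18,\qquad|\Psi(x,y,\omega)-S(y,\omega)|\le\tfrac18|x-y| .
\end{equation}
By property (a), the sets $E_{ji}+\Phi_{ji}(x-y)$ are disjoint as $i$ varies. Hence \eqref{cm} shows that, for every Borel function $g\ge0$,
\begin{equation}\label{psi2}
\int_{A(y)}g(\Psi(x,y,\omega))\,\W(d\omega)\le2\sum_i\int_{E_{ji}+\Phi_{ji}(x-y)}g(S(x,\omega))\,\W(d\omega)\le2Pg(x).
\end{equation}

{\em Step 2: reaching a small ball.} Let $O=O_\rho$ be the set in Hypothesis \ref{hyp}(iv) with $\rho=(1-\kappa)r_0/4$, and let $a=\W(O)$. Given $R\ge1$, to be chosen in Step 4, let $m$ be the least integer such that $2R\kappa^m\le r_0/4$. If $\omega_1,\ldots,\omega_m\in O$, then $|w_k^x|\le\kappa^k|x|+r_0/4$ for $k\le m$. Use the bound on $D_xS$ in Hypothesis \ref{hyp}(iv) with $2\eps=(1-\kappa^2)(1-\theta)\eta$. By the chain rule, there is $M\ge1$, independent of $R$, such that
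\begin{equation}\label{steer}
|w_m^x|\le r_0/2,\qquad\|D_xw_m^x\|\le M^mU(x)^{1-\theta},\qquad|x|<2R .
\end{equation}

{\em Step 3: the controlled mean.} Let $n$ be the least positive integer such that $K_1(M/a)^m2^{-n}\le\frac14$, and set $L=m+n$. Note that
\begin{equation}\label{logR}
L\le C(1+\log R),\qquad\text{with $C$ independent of $R$.}
\end{equation}
Define a reference trajectory by $y_m=0$ and $y_k=S(y_{k-1},\omega_k)$ for $m<k\le L$. Let $\Omega_*$ be the event on which $\omega_k\in O$ for $k\le m$ and $\omega_k\in A(y_{k-1})$ for $m<k\le L$. This event does not depend on $x$, and $\PP(\Omega_*)\ge a^m2^{-n}$.

On $\Omega_*$, for $|x|<2R$, we set
\[
x_k=w_k^x\quad(k\le m),\qquad x_k=\Psi(x_{k-1},y_{k-1},\omega_k)\quad(m<k\le L).
\]
By \eqref{steer} and \eqref{psi1}, $|x_k-y_k|\le r_0/2$ for $m\le k\le L$, so the definition makes sense. Moreover, $x_L$ stays in a bounded set and is a $C^1$ function of $x$, with
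\begin{equation}\label{dxL}
\|D_xx_L\|\le8^{-n}M^mU(x)^{1-\theta}.
\end{equation}
Conditioning successively on $\F_{L-1},\ldots,\F_m$ and using \eqref{psi2}, we get $\E[\one_{\Omega_*}g(x_L)]\le2^nP_Lg(x)$ for $g\ge0$. Therefore
\begin{equation}\label{dom}
\E[g(x_L)\mid\Omega_*]\le4^na^{-m}P_Lg(x).
\end{equation}

For $f\in\X$, the function $h(x)=\E[f(x_L)\mid\Omega_*]$ is of class $C^1$ in $\{|x|<2R\}$. By \eqref{lyap}, $P_L|Df|\le K_1U^\theta G_Lf$. Hence \eqref{dxL}, \eqref{dom} and the choice of $n$ give
\begin{equation}\label{h1}
|Dh|\le K_1(M/a)^m2^{-n}\,U\,G_Lf\le\tfrac14U\,G_Lf .
\end{equation}
From \eqref{dom} with $g=|f-P_Lf(x)|$ and from \eqref{rough2} we also obtain
\begin{equation}\label{h2}
|h-P_Lf|\le4^na^{-m}C_0^L\,U^\theta G_Lf .
\end{equation}

{\em Step 4: large data.} Take $\chi\in C^1(H)$ with $\one_{B_R}\le\chi\le\one_{B_{3R/2}}$ and $|D\chi|\le3$, and define
\[
\RR f=\chi h+(1-\chi)P_Lf .
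\]
Estimate \eqref{R2} follows from \eqref{h2}. In the identity
\[
D\RR f=\chi Dh+(1-\chi)DP_Lf+(h-P_Lf)D\chi,
\]
the last two terms vanish on $B_R$. Outside $B_R$, by \eqref{rough1} and \eqref{h2}, the norm of their sum is at most
\[
4(4C_0/a)^Le^{-(1-\theta)\eta R^2}\,U\,G_Lf .
\]
By \eqref{logR}, we can fix $R$ so large that the numerical factor is at most $\frac14$. Together with \eqref{h1}, this proves \eqref{R1}. Since $\RR f$ and $G_Lf$ are bounded, $\RR f\in\X$.
\end{proof}

\section{Pointwise estimates for the transition semigroup}\label{sect-4}

We first remove the exponential growth from \eqref{rough2}. The result is a Poincar\'e inequality for the transition probabilities, uniform in time.

\begin{thm}\label{thm-poi}
There exists $C_1>0$ such that, for all $f\in\X$, $x\in H$ and $n,N\ge1$,
\begin{align}
\|f(w_n^x)-P_nf(x)\|_q&\le C_1U(x)^\theta G_nf(x),\label{poi}\\
|P_{NL}f(x)-\RR^Nf(x)|&\le C_1U(x)^\theta G_{NL}f(x).\label{PR}
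\end{align}
\end{thm}

\begin{proof}
Set $f_j=\RR^jf$. By \eqref{R1} and \eqref{rule},
\begin{equation}\label{fj}
|Df_j|\le2^{-j}\,U\,G_{jL}f .
\end{equation}
Let $n=\ell+NL$ with $\ell,N\ge0$, and write
\[
f(w_n)-f_N(w_\ell)=\sum_{j=0}^{N-1}Y_j,\qquad Y_j=f_j(w_{n-jL})-f_{j+1}(w_{n-(j+1)L}).
\]
By \eqref{rough2}, \eqref{R2} and \eqref{fj}, for every $y\in H$,
\[
\|f_j(w_L^y)-f_{j+1}(y)\|_q\le CU(y)^\theta G_Lf_j(y)\le C2^{-j}U(y)^\theta G_{(j+1)L}f(y).
\]
Conditioning on $\F_{n-(j+1)L}$ and using \eqref{holder}, we get $\|Y_j\|_q\le C2^{-j}U(x)^\theta G_nf(x)$. Hence
\begin{equation}\label{tele}
\|f(w_n)-f_N(w_\ell)\|_q\le CU(x)^\theta G_nf(x).
\end{equation}
For $\ell=0$, taking expectations gives \eqref{PR}.

Given $n\ge1$, choose instead $\ell\in\{1,\ldots,L\}$. By \eqref{rough2} and \eqref{fj},
\[
\|f_N(w_\ell)-P_\ell f_N(x)\|_q\le C_0^LU(x)^\theta G_nf(x).
\]
So $f(w_n)$ is within $CU(x)^\theta G_nf(x)$ of a constant in $L^q$, and within twice this distance of its mean.
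\end{proof}

\begin{thm}\label{thm-grad}
There exist $C,\gamma>0$ such that
\begin{equation}\label{grad}
|DP_nf(x)|\le Ce^{-\gamma n}\,U(x)\big(P_n(U^{-p}|Df|^p)(x)\big)^{1/p}
\end{equation}
for all $f\in\X$, $x\in H$ and $n\ge0$.
\end{thm}

\begin{proof}
Let $c_n$ be the least constant such that $|DP_nf|\le c_nUG_nf$ for all $f\in\X$. Then $c_0=1$, $c_n\le C_0^n$ and, by \eqref{rule}, $c_{n+m}\le c_nc_m$. So it suffices to find $T\in\N$ with $c_T\le\frac12$.

{\em Step 1: the sequence $(c_n)$ is bounded.} Let $n\ge2$ and apply \eqref{ly}, with $\alpha=\frac12$, to $P_{n-2}f$. Since $P_{n-2}f(w_2)=\E[f(w_n)\mid\F_2]$, estimate \eqref{poi} gives
\[
\E|P_{n-2}f(w_2)-P_nf(x)|\le C_1U(x)G_nf(x).
\]
Thus $c_n\le\frac12c_{n-2}+C_{1/2}C_1$, and $c_*:=\sup_nc_n$ is finite.

{\em Step 2: a decomposition.} Fix $N\ge1$ with $c_*2^{-N}\le\frac18$. Fix $\alpha>0$ with $\alpha c_*^2(c_*+1)\le\frac18$, and let $R$ and $C_\alpha$ be given by Proposition \ref{pro-ly}. We take $T=2n+NL$, with $n$ to be chosen. Given $f\in\X$, set $g=P_{NL}f-f_N\in\X$, where $f_N=\RR^Nf$. Then
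\[
P_Tf=P_{2n}f_N+P_{2n}g .
\]
By \eqref{fj} and \eqref{PR},
\begin{equation}\label{first}
|DP_{2n}f_N|\le c_*2^{-N}UG_Tf\le\tfrac18UG_Tf,
\end{equation}
\begin{equation}\label{gbounds}
|g|\le C_1U^\theta G_{NL}f,\qquad|Dg|\le(c_*+1)UG_{NL}f .
\end{equation}

Fix $x\in H$. For a bounded Borel function $u$, consider the martingale $M_k(u)=\E[u(w_{2n})\mid\F_{2k}]$ and the seminorms
\[
\Delta_k(u)=\Big\|\one_{B_R}(w_{2k})\,\E\big[|M_{k+1}(u)-M_k(u)|\bigm|\F_{2k}\big]\Big\|_p,\qquad0\le k<n .
\]
Let $g_k=P_{2n-2k-2}g$, so that $P_{2n}g=P_{2k}P_2g_k$, $g_k(w_{2k+2})=M_{k+1}(g)$ and $P_2g_k(w_{2k})=M_k(g)$. Applying \eqref{ly} to $g_k$ at the point $w_{2k}$, we get
\[
|DP_{2n}g(x)|\le c_*U(x)\,G_{2k}(P_2g_k)(x)\le c_*U(x)\big(\alpha\,G_{2k+2}g_k(x)+C_\alpha\Delta_k(g)\big).
\]
By \eqref{rule} and \eqref{gbounds}, $G_{2k+2}g_k\le c_*G_{2n}g\le c_*(c_*+1)G_Tf$. Therefore, for every $k<n$,
\begin{equation}\label{second}
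|DP_{2n}g(x)|\le U(x)\big(\tfrac18G_Tf(x)+c_*C_\alpha\Delta_k(g)\big).
\end{equation}

{\em Step 3: one increment is small.} Split $g=g'+g''$, where $g'=g\one_{B_\rho}$. By \eqref{gbounds},
\[
|g''|\le C_1e^{-(1-\theta)\eta\rho^2}\,U\,G_{NL}f .
\]
Hence, by H\"older's inequality and \eqref{lyap}, for $y\in B_R$ and $k<n$,
\[
P_{2n-2k}|g''|(y)\le C_1K_1e^{\eta R^2-(1-\theta)\eta\rho^2}G_{T-2k}f(y).
\]
The conditional expectation in $\Delta_k(g'')$ is at most $2P_{2n-2k}|g''|(w_{2k})$. It follows that
\[
\Delta_k(g'')\le2C_1K_1e^{\eta R^2-(1-\theta)\eta\rho^2}G_Tf(x).
\]
We fix $\rho$, independently of $n$, so that $c_*C_\alpha\Delta_k(g'')\le\frac18G_Tf(x)$ for all $k<n$.

On the other hand, \eqref{gbounds} gives $\|g'(w_{2n})\|_p\le C_1e^{\eta\rho^2}G_Tf(x)$. By \eqref{burk} and Jensen's inequality,
\[
\min_{k<n}\Delta_k(g')\le C_pC_1e^{\eta\rho^2}n^{-1/(p\vee2)}G_Tf(x).
\]
We fix $n$, independently of $x$ and $f$, so that $c_*C_\alpha\min_k\Delta_k(g')\le\frac18G_Tf(x)$. Using \eqref{second} with a minimizing $k$ and adding \eqref{first}, we conclude that $c_T\le\frac12$.
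\end{proof}

\section{Poincar\'e inequalities and Wasserstein contraction}\label{sect-5}

By \eqref{lyap} and Hypothesis \ref{hyp}(i), the laws of $w_n^0$ form a tight family. Since $P$ is Feller, it admits an invariant probability measure $\mu$. By \eqref{grad}, $P_nf(x)-P_nf(0)\to0$ for all $x\in H$ and $f\in C_b^1(H)$. Integrating with respect to $\mu$, we find that $P_nf(0)\to\mu(f):=\int_Hf\,d\mu$. Hence $\mu$ is unique and the law of $w_n^0$ converges weakly to $\mu$.

\begin{thm}\label{thm-mu}
There exist $C,\gamma>0$ such that, for all $f\in\X$ and $n\ge0$,
\begin{align}
\|U^{-1}DP_nf\|_{L^p(\mu)}&\le Ce^{-\gamma n}\|U^{-1}Df\|_{L^p(\mu)},\label{gap}\\
\|P_nf-\mu(f)\|_{L^q(\mu)}&\le Ce^{-\gamma n}\|U^{-1}Df\|_{L^p(\mu)}.\label{poimu}
\end{align}
\end{thm}

\begin{proof}
To get \eqref{gap}, divide \eqref{grad} by $U$, raise it to the power $p$ and integrate with respect to $\mu$. The functions $f$ and $U^{-p}|Df|^p$ are bounded and continuous. So we can let $n\to\infty$ in \eqref{poi}, with $x=0$, and we obtain $\|f-\mu(f)\|_{L^q(\mu)}\le C_1\|U^{-1}Df\|_{L^p(\mu)}$. Applying this inequality to $P_nf$ and using \eqref{gap}, we get \eqref{poimu}.
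\end{proof}

The next statement is an instance of the duality studied in \cite{Ku}. We include the short argument needed in our setting.

\begin{thm}\label{thm-wass}
There exist $C,\gamma>0$ such that, for all $x,y\in H$ and $n\ge0$,
\[
\mathcal W_{p'}\big(P_n(x,\cdot),P_n(y,\cdot)\big)\le Ce^{-\gamma n}\max\{U(x),U(y)\}\,|x-y| .
\]
\end{thm}

\begin{proof}
Call $b$ the right-hand side, with the constants of \eqref{grad}. Let $\Pi$ be an orthogonal projection of finite rank. For $\tau\in[0,1]$, let $m_\tau$ be the law of $\Pi w_n^{x+\tau(y-x)}$. If $\varphi\in C_c^\infty((0,1)\times\Pi H)$, then the integral over $(0,1)$ of $\frac d{d\tau}\int\varphi(\tau,\cdot)\,dm_\tau$ vanishes. Hence \eqref{grad} gives
\[
\Big|\int_0^1\!\!\int\partial_\tau\varphi\,dm_\tau d\tau\Big|\le b\,\Big(\int_0^1\!\!\int|\nabla\varphi|^p\,dm_\tau d\tau\Big)^{1/p}.
\]
By the Hahn--Banach theorem, there is a vector field $v$, with norm at most $b$ in $L^{p'}(dm_\tau d\tau)$, such that $\partial_\tau m_\tau+\operatorname{div}(v_\tau m_\tau)=0$. For a weakly continuous solution of this equation with finite moments, \cite[Theorem 8.3.1]{AGS} gives $\mathcal W_{p'}(m_0,m_1)\le\int_0^1\|v_\tau\|_{L^{p'}(m_\tau)}d\tau\le b$. Finally, let $\Pi$ increase to the identity. By \eqref{lyap} and dominated convergence, $\|w_n^z-\Pi w_n^z\|_{p'}\to0$ for $z=x,y$, and the assertion follows.
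\end{proof}

The Poincar\'e inequality also shows that stationary laws of observables have no thin regions.

\begin{cor}\label{cor-law}
Let $F\in C^1(H)$ be such that $|DF|$ grows at most polynomially. Let $a<b$ satisfy $\mu(F\le a)>0$ and $\mu(F\ge b)>0$. For every $\eps>0$ there exists $c>0$ such that
\[
\mu(F\in A)\ge c\operatorname{Leb}(A)^{1+\eps}
\]
for every Borel set $A\subset(a,b)$.
\end{cor}

\begin{proof}
Take $q=1$ and $p=1+\eps$. For $0\le\psi\in C_c((a,b))$, set $f(x)=\int_a^{F(x)}\psi(\tau)d\tau$. Then $f\in\X$ and $|Df|\le CU\psi(F)$. Moreover, $f=0$ on $\{F\le a\}$ and $f=\int_a^b\psi$ on $\{F\ge b\}$. So \eqref{poimu} with $n=0$ yields
\[
\min\{\mu(F\le a),\mu(F\ge b)\}\int_a^b\psi\le C\|\psi(F)\|_{L^p(\mu)} .
\]
Letting $\psi$ increase to $\one_A$ proves the claim for open sets. The general case follows from the outer regularity of the law of $F$.
\end{proof}

\section{Example: the Navier--Stokes equations}\label{sect-6}

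Let $H$ be the space of functions in $L^2(\mathbb T^2)$ with zero mean. For $k\in\Z^2\setminus\{0\}$, let $e_k$ be the function $\sin(k\cdot z)$ if $k_2>0$, or if $k_2=0$ and $k_1>0$, and $\cos(k\cdot z)$ otherwise. Let $\mathcal Z\subset\Z^2\setminus\{0\}$ be a set with $d$ elements such that $\mathcal Z=-\mathcal Z$, and let $Q:\R^{\mathcal Z}\to H$ be given by $Qu=\sum_{k\in\mathcal Z}q_ku_ke_k$, with $q_k>0$. As in \cite[Assumption 1]{HM08}, we require that
\begin{equation}\label{hormander}
\mathcal Z\text{ generates }\Z^2\text{ and contains two vectors of different lengths.}
\end{equation}
For instance, $\mathcal Z=\{\pm(1,0),\pm(1,1)\}$ is allowed. We consider \eqref{ns}, where $W$ is a standard Brownian motion in $\R^{\mathcal Z}$, and we denote by $\{P_t\}_{t\ge0}$ its transition semigroup.

\begin{thm}\label{thm-ns}
Let $\nu>0$ and $\bar g\in\R^{\mathcal Z}$, assume \eqref{hormander}, and let $\mu$ be the invariant measure of \eqref{ns}. For all $1\le q<p<\infty$ and $\eta>0$ there exist $C,\gamma>0$ such that
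\begin{align}
|DP_tf(x)|&\le Ce^{\eta|x|^2-\gamma t}\big(P_t|Df|^p(x)\big)^{1/p},\label{ns1}\\
\mathcal W_{p'}\big(P_t(x,\cdot),P_t(y,\cdot)\big)&\le Ce^{\eta\max\{|x|^2,|y|^2\}-\gamma t}|x-y|,\label{ns2}\\
\|P_tf-\mu(f)\|_{L^q(\mu)}&\le Ce^{-\gamma t}\|Df\|_{L^p(\mu)}\label{ns3}
\end{align}
for all $t\ge0$, $x,y\in H$ and $f\in C_b^1(H)$. In particular, \eqref{intro-poi} holds. All the results of Sections \ref{sect-4} and \ref{sect-5} hold as well, and Corollary \ref{cor-law} applies to the enstrophy $|x|^2$ and to the energy $\|\mathcal Kx\|_{L^2}^2$.
\end{thm}

\begin{proof}
Let $S(x,\omega)$ be the solution of \eqref{ns} at time $1$ when $W$ is replaced by $\omega$. Hypotheses \ref{hyp}(i) and (iv) are contained in Lemma \ref{lem-det}. The first part of Hypothesis \ref{hyp}(iii) follows from \eqref{expmom}, with $\theta_0=e^{-\nu}$. For the second part, combine \eqref{DS}, \eqref{J} and \eqref{expmom} with Jensen's inequality. The same argument shows that $\|J_{0,\tau}\|$ satisfies the bounds required of $Z_x$, uniformly in $\tau\in[0,1]$.

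For Hypothesis \ref{hyp}(ii) we use the following result of Mattingly and Pardoux \cite[Propositions 3.4 and 3.5]{MP}: if $\bar g=0$ and \eqref{hormander} holds, then for every $x\in H$, almost surely,
\[
\int_0^1|Q^*J_{\tau,1}^*\varphi|^2d\tau>0\qquad\text{for all }\varphi\in H\setminus\{0\}.
\]
(It is written in \cite{MP} with $q_k=1$. The amplitudes enter its proof only as nonzero factors, and the general form is the one used in \cite{HM06,HM08}.) By \eqref{DS}, this says that $D_\omega S(x,\omega)\CM$ is dense in $H$. The case $\bar g\ne0$ follows, because the translation by $t\mapsto t\bar g$ preserves $\W$-null sets.

We now apply Theorem \ref{thm-grad} with $U=e^{\eta_1|\cdot|^2}$, where $\eta_1=\min\{\eta/2,\lambda/(2s)\}$. Write $t=n+\tau$ with $n$ an integer and $\tau\in[0,1)$. By \eqref{expmom} and the bound on $J_{0,\tau}$, we have $\big\|\,\|J_{0,\tau}\|\,U(w_\tau)\big\|_{s}\le CU(x)^2$. As in Lemma \ref{lem-rough}, we can differentiate $P_tf=P_\tau P_nf$ under the expectation, and we get
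\[
|DP_tf(x)|\le CU(x)^2\Big\|\frac{|DP_nf|}U(w_\tau)\Big\|_p\le Ce^{-\gamma n}U(x)^2\big(P_t|Df|^p(x)\big)^{1/p}.
\]
This is \eqref{ns1}. The proof of Theorem \ref{thm-wass}, with $t$ in place of $n$, then gives \eqref{ns2}. Finally, $\mu$ is the unique invariant measure of $P_1$ and $P_\tau$ is a contraction in $L^q(\mu)$, so \eqref{ns3} follows from \eqref{poimu}.
\end{proof}

\appendix

\section{A priori estimates}

The bounds in this appendix are standard (cf. \cite{HM06,KS12}). We prove them in the form used above. Set $B(a,b)=(\mathcal Ka)\cdot\nabla b$. Since $\mathcal Ka$ is divergence free and $\|\mathcal Ka\|_{L^\infty}\le C|a|^{1/2}|\nabla a|^{1/2}$, we have $\langle B(a,b),b\rangle=0$ and
\begin{equation}\label{bil}
|\langle B(a,b),c\rangle|\le C|a|^{1/2}|\nabla a|^{1/2}\min\{|b||\nabla c|,|\nabla b||c|\}.
\end{equation}
Let $J_{\tau,t}$ be the solution operator of the linearized equation $\xi'=\nu\Delta\xi-B(w,\xi)-B(\xi,w)$.

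\begin{lem}\label{lem-det}
The map $S$ satisfies Hypotheses {\rm\ref{hyp}(i)} and {\rm(iv)}. For $t\in[0,1]$, the map $x\mapsto w_t$ is of class $C^1$, and
\begin{equation}\label{DS}
D_xw_t=J_{0,t},\qquad D_\omega S(x,\omega)k=\int_0^1J_{\tau,1}Qk'(\tau)\,d\tau\quad(k\in\CM).
\end{equation}
Moreover, for every $\eps>0$,
\begin{equation}\label{J}
\|J_{\tau,t}\|\le C_\eps\exp\Big(\eps\int_0^t|\nabla w_u|^2du\Big),\qquad0\le\tau\le t\le1 .
\end{equation}
\end{lem}

\begin{proof}
Set $z(t)=Q(\omega(t)+t\bar g)$, $\zeta=\sup_{[0,1]}|z|$ and $v=w-z$. Then $v$ is the unique solution in $Y=L^2(0,1;H^1)\cap H^1(0,1;H^{-1})\subset C([0,1];H)$ of
\begin{equation}\label{veq}
v'=\nu\Delta(v+z)-B(v+z,v+z),\qquad v(0)=x
\end{equation}
(see \cite[Chapter 2]{KS12}). Since $z$ takes values in a fixed finite dimensional space of trigonometric polynomials and $\langle B(v+z,v),v\rangle=0$,
\begin{equation}\label{ven}
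\tfrac12\tfrac d{dt}|v|^2+\nu|\nabla v|^2\le C\zeta(1+\zeta+|v|)|v| .
\end{equation}
So $v$ is bounded in $Y$ when $(x,\omega)$ ranges in a bounded set.

By \eqref{bil} and Young's inequality, a solution of the linearized equation with an additional source $h$ satisfies
\begin{equation}\label{xien}
\tfrac d{dt}|\xi|^2+\nu|\nabla\xi|^2\le C|\nabla w|^{4/3}|\xi|^2+C\|h\|_{H^{-1}}^2 .
\end{equation}
This gives \eqref{J}, and shows that the linearized problem defines an isomorphism from $Y$ onto $L^2(0,1;H^{-1})\times H$. By \eqref{bil}, problem \eqref{veq} describes the zeros of a continuous polynomial map from $Y\times H\times E$ to $L^2(0,1;H^{-1})\times H$. By the implicit function theorem, $(x,\omega)\mapsto v$ is of class $C^1$, and by \eqref{xien} its derivative is bounded on bounded sets. Differentiating the equation yields \eqref{DS}.

Let $(x,\omega)$ and $\xi(0)$ range in bounded sets. By \eqref{bil}, the terms $B(w,w)$, $B(w,\xi)$ and $B(\xi,w)$ are bounded in $L^4(0,1;H^{-1})$. The norm of $e^{\nu t\Delta}$ from $H^{-1}$ to $H^{1/4}$ is at most $Ct^{-5/8}$, which belongs to $L^{4/3}(0,1)$. By Duhamel's formula, $w_1$ and $\xi(1)$ are bounded in $H^{1/4}$. This proves the compactness properties in Hypothesis \ref{hyp}(i).

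Finally, if $\zeta$ is small, then \eqref{ven} and $|\nabla v|\ge|v|$ give
\[
|w_1|\le e^{-\nu/2}|x|+C\zeta,\qquad\int_0^1|\nabla w|^2dt\le C(1+|x|^2).
\]
In view of \eqref{J}, Hypothesis \ref{hyp}(iv) holds with $\kappa=e^{-\nu/2}$, taking for $O_\rho$ a small ball in $E$ centred at the path $t\mapsto-t\bar g$.
\end{proof}

\begin{lem}
Let $\lambda=\nu/(8\|Q\|^2)$. There exists $K_0\ge1$ such that, for all $\tau\in[0,1]$ and $x\in H$,
\begin{equation}\label{expmom}
\E\exp\Big(\lambda|w_\tau|^2+\frac{\lambda\nu e^{-\nu}}4\int_0^\tau|\nabla w_t|^2dt\Big)\le K_0\exp\big(\lambda e^{-\nu\tau}|x|^2\big).
\end{equation}
\end{lem}

\begin{proof}
By It\^o's formula and $|w|\le|\nabla w|$,
\[
d|w|^2\le\big(C-\tfrac32\nu|\nabla w|^2\big)dt+2\langle w,Q\,dW\rangle .
\]
Multiply by $e^{\nu(t-\tau)}$ and integrate. With
\[
V=\int_0^\tau e^{\nu(t-\tau)}|\nabla w_t|^2dt,\qquad N=2\int_0^\tau e^{\nu(t-\tau)}\langle w_t,Q\,dW_t\rangle,
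\]
we get $|w_\tau|^2+\frac\nu2V\le e^{-\nu\tau}|x|^2+C+N$. The quadratic variation of $N$ satisfies $\langle N\rangle\le4\|Q\|^2V$, so $\frac{\lambda^2}2\langle N\rangle\le\frac{\lambda\nu}4V$. The claim follows from $\E\exp(\lambda N-\frac{\lambda^2}2\langle N\rangle)\le1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{AFL} L. Angiuli, S. Ferrari, L. Lorenzi, \emph{Regularity results for elliptic and parabolic systems of partial differential equations}, arXiv preprint, 2024.

\bibitem{BGL} D. Bakry, I. Gentil, M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem{BDD} V. Barbu, G. Da Prato, A. Debussche, \emph{The Kolmogorov equation associated to the stochastic Navier--Stokes equations in 2D}, Infin. Dimens. Anal. Quantum Probab. Relat. Top. \textbf{7} (2004), 163--182.

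\bibitem{Bau} F. Baudoin, \emph{Wasserstein contraction properties for hypoelliptic diffusions}, arXiv:1602.04177.

\bibitem{BKL} J. Bricmont, A. Kupiainen, R. Lefevere, \emph{Ergodicity of the 2D Navier--Stokes equations with random forcing}, Comm. Math. Phys. \textbf{224} (2001), 65--81.

\bibitem{Bur} D. L. Burkholder, \emph{Martingale transforms}, Ann. Math. Statist. \textbf{37} (1966), 1494--1504.

\bibitem{DP} G. Da Prato, \emph{Kolmogorov equations for stochastic PDEs}, Birkh\"auser, 2004.

\bibitem{EMS} W. E, J. C. Mattingly, Ya. Sinai, \emph{Gibbsian dynamics and ergodicity for the stochastically forced Navier--Stokes equation}, Comm. Math. Phys. \textbf{224} (2001), 83--106.

\bibitem{GM} B. Goldys, B. Maslowski, \emph{Exponential ergodicity for stochastic Burgers and 2D Navier--Stokes equations}, J. Funct. Anal. \textbf{226} (2005), 230--255.

\bibitem{H} M. Hairer, \emph{Exponential mixing properties of stochastic PDEs through asymptotic coupling}, Probab. Theory Related Fields \textbf{124} (2002), 345--380.

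\bibitem{HM06} M. Hairer, J. C. Mattingly, \emph{Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing}, Ann. of Math. \textbf{164} (2006), 993--1032.

\bibitem{HM08} M. Hairer, J. C. Mattingly, \emph{Spectral gaps in Wasserstein distances and the 2D stochastic Navier--Stokes equations}, Ann. Probab. \textbf{36} (2008), 2050--2091.

\bibitem{KNS} S. Kuksin, V. Nersesyan, A. Shirikyan, \emph{Exponential mixing for a class of dissipative PDEs with bounded degenerate noise}, Geom. Funct. Anal. \textbf{30} (2020), 126--187.

\bibitem{KS00} S. Kuksin, A. Shirikyan, \emph{Stochastic dissipative PDE's and Gibbs measures}, Comm. Math. Phys. \textbf{213} (2000), 291--330.

\bibitem{KS12} S. Kuksin, A. Shirikyan, \emph{Mathematics of two-dimensional turbulence}, Cambridge University Press, 2012.

\bibitem{Ku} K. Kuwada, \emph{Duality on gradient estimates and Wasserstein controls}, J. Funct. Anal. \textbf{258} (2010), 3758--3774.

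\bibitem{LXZ} Z. Liu, S. Xiang, Z. Zhang, \emph{Exponential mixing for the stochastic Navier--Stokes equation with localized noise}, arXiv:2608.28964.

\bibitem{MP} J. C. Mattingly, \'E. Pardoux, \emph{Malliavin calculus for the stochastic 2D Navier--Stokes equation}, Comm. Pure Appl. Math. \textbf{59} (2006), 1742--1790; arXiv:math/0407215.

\bibitem{M1} P. Monmarch\'e, \emph{Wasserstein contraction and Poincar\'e inequalities for elliptic diffusions at high temperature}, arXiv:2201.07523.

\bibitem{M2} P. Monmarch\'e, \emph{Long-time $L^p$ Wasserstein contraction for diffusion processes without global dissipativity}, arXiv:2603.00773.

\bibitem{MW} P. Monmarch\'e, S. Wang, \emph{Logarithmic Sobolev inequalities for non-equilibrium steady states}, arXiv:2309.07858.

\bibitem{Pi} G. Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, in: Probability and analysis (Varenna, 1985), Lecture Notes in Math. \textbf{1206}, Springer, 1986, 167--241.

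\bibitem{W} F.-Y. Wang, \emph{Exponential contraction in Wasserstein distances for diffusion semigroups with negative curvature}, Potential Anal. \textbf{53} (2020), 1123--1144.

\end{thebibliography}

\end{document}
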